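# Almost every dissipative flow on an orientable surface is Morse–Smale

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider vector fields with hyperbolic zeros on a closed orientable surface of any genus, and suppose that the divergence has the same sign at all saddles. We prove that in a generic finite-parameter family almost every such field with at least one zero is Morse–Smale. In particular it has finitely many physical measures, and their basins cover almost every point. This is a measure-theoretic form of Peixoto's theorem, and it gives the finiteness assertion of Palis's conjecture in this class. The main step is a full-measure mode-locking theorem for generalized interval exchange maps with gaps and power-law critical points, with no restriction on the combinatorics.

## 1. Introduction

### Background

Saghin and Vargas [SV] and Palmisano [Pa] studied the physical measures of Cherry flows on the torus with one saddle and one source. Yang [Y] completed that study: each such flow has a unique physical measure, with basin of full measure.

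The question behind this work is Palis's conjecture [P]. It predicts that a typical system has finitely many physical measures, whose basins cover almost every point. Here "typical" means almost every parameter in a generic finite-parameter family.

On orientable surfaces, Peixoto [Pe] proved that Morse–Smale fields are open and dense. This does not make them typical. On the torus without zeros, irrational rotation numbers occupy parameter sets of positive measure [H]. To my knowledge, full-measure results in the presence of singularities were known in two settings.

* **Genus one.** Irrational rotation numbers occupy a null set of parameters for families of Cherry fields and circle maps with flat spots, under expansion hypotheses (Boyd [B], Veerman [V], and Levi–Okunev [LO] for several flat spots). The same holds for critical circle maps (Świątek [Sw]) and for piecewise affine circle homeomorphisms with two breaks (Ghazouani [G]).
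* **Uniform contractions.** Almost every injective piecewise contraction of an interval is asymptotically periodic (Nogueira–Pires–Rosales [NPR]).

In higher genus the return maps are generalized interval exchange maps with gaps. They can realize very rich recurrent dynamics [MP]. Morse–Smale behaviour is nevertheless expected to be typical [FSU, §1.1].

### Results

Let $M$ be a closed connected orientable surface. Let $\mathcal U$ be the $C^1$-open set of vector fields such that

* there is at least one zero (automatic unless $M$ is the torus), and all zeros are hyperbolic;
* the divergence is negative at every saddle, or positive at every saddle.

Any number of sinks and sources is allowed, and nothing is assumed away from the zeros. The Cherry flows of [Pa] belong to $\mathcal U$.

**Theorem A.** *Let $1\le r\le\infty$ and $k\ge1$. For a residual set of $C^r$ families $(X_\lambda)_{\lambda\in[0,1]^k}$ of vector fields on $M$, the field $X_\lambda$ is Morse–Smale for Lebesgue almost every $\lambda$ such that $X_\lambda\in\mathcal U$.*

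*For these $\lambda$ there are finitely many physical measures, each carried by a sink or an attracting closed orbit, and their basins cover almost all of $M$.*

Theorem A follows from a one-dimensional theorem with no genericity hypothesis. Let $\Sigma$ be a finite disjoint union of circles $\mathbb R/\mathbb Z$, and let $\Omega\subset\Sigma$ be a finite union of disjoint open arcs. A **dissipative exchange** is an injective map $f:\Omega\to\Sigma$ with two properties:

* on each arc, $f$ is an increasing $C^2$ diffeomorphism onto its image;
* near each end $c$ of each arc, $f=\phi(|\psi|^\ell)$, where $\ell>1$, and $\phi,\psi$ are local $C^2$ diffeomorphisms with $\psi(c)=0$.

The exponent may vary from end to end. Put $f_t(x)=f(x+t)$, $\mathcal C=\partial\Omega$ and $\mathcal V=\partial f(\Omega)$. A **connection** of length $n\ge0$ from $v\in\mathcal V$ to $c\in\mathcal C$, at the parameter $t$, is a relation $f_t^n(v)+t=c$.

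**Theorem B.** *Let $f$ be any dissipative exchange. For almost every $t$, the map $f_t$ has no connection and has finitely many periodic orbits, all hyperbolic. Every infinite forward or backward orbit converges to one of them.*

Saddles of both signs and non-orientable surfaces are not treated. Neither is the affine case $\ell=1$, which is the subject of a conjecture of Ghazouani (see [FSU]).

### Plan

We split the bad parameters according to whether their itineraries contain arbitrarily high powers of words. A high power produces a nearby interval of parameters with periodic orbits (§5). If powers are bounded, we show that a density point would be surrounded by well-isolated connections at all places and scales. Following a nested sequence of these connections contradicts the power law (§6).

The distortion estimates of §2 are standard [MS, Ch. IV]. The choice of a shortest interval in §5 comes from the theory of critical circle maps [Sw]. The use of nested connections was suggested by the Smillie–Vorobets method for finding cylinders on translation surfaces (see [Vo]).

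## 2. Setting and distortion

Let $E$ be the Borel set of $t\in[0,1]$ for which $f_t$ has no connection and no periodic point, but has arbitrarily long orbit segments. Sections 2–6 prove
$$|E|=0. \tag{2.1}$$

Lift each branch equivariantly to the circles $\mathbb R/10\mathbb Z$. This gives a dissipative exchange with the same set $E$. So we assume that the circles have length 10 and that the arcs of $\Omega$ and $f(\Omega)$ have length at most 1. Intersections of such arcs are connected, and their points are unambiguously ordered. We freely use mirror images of statements, obtained by $x\mapsto-x$, $t\mapsto-t$.

Write $g_t=f_t^{-1}$. The **word** of length $n$ of $x$ lists the arcs of $\Omega$ containing $f_t^k(x)+t$, for $0\le k<n$. Along a fixed word, $f_t^n(x)$ increases in both $x$ and $t$. The points with a given nonempty word form an open arc, called a **cell**. Its image under $f_t^n$ is an **image cell**.

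For $c\in\mathcal C$ put
$$y_n(t)=y_n^c(t)=g_t^n(c-t),\qquad S_n(x)=\sum_{k=0}^n\frac1{Df_t^k(x)}.$$
Then $-y_n'(t)=S_n(y_n(t))$. The endpoints of cells of length $n$ have the form $y_k^c(t)$ with $k<n$. Those of image cells have the form $f_t^k(v)$ with $v\in\mathcal V$ and $k<n$. No point of $\mathcal V$ lies in the image of $f_t$.

Suppose a parameter interval contains no connection of length less than $n$. On it, each of $f_t^n(v)$ and $y_n^c(t)$ is either nowhere defined, or everywhere defined with a constant word. So it contains at most one connection of length $n$ from $v$ to $c$. By induction, there are finitely many connections of each length in $[0,1]$. If the interval does contain such a connection, then $v$ and $y_n^c(t)$ have the same word throughout it, and hence
$$f_t^n\text{ is defined on the arc between }v\text{ and }y_n^c(t). \tag{2.2}$$

A **strip** $(J,n)$ at the parameter $t$ is an arc $J$ on which $f_t^n$ is defined. Its **floors** are the arcs $f_t^kJ$, $0\le k\le n$. Its **total length** is the sum of their lengths. A word is **$K$-free** if it has no factor $\mathbf u^K$ with $\mathbf u$ nonempty.

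**Lemma 1.** *If the word of $(J,n)$ is $K$-free, then floors whose indices differ by $q$, with $0<q\le n/K$, are disjoint. Hence each point lies in at most $K$ floors, and the total length is at most $K|\Sigma|$.*

*Proof.* If two floors with index difference $q$ meet, then by injectivity all such pairs meet. The word then has period $q$, so $Kq>n$. ∎

**Lemma 2.** *Let $(J,n)$ have total length at most $\Lambda$. Put $\Phi=f_t^n|_J$, $G=\Phi^{-1}$ and $\omega=(D\Phi)^{-1/2}$. There are constants $C=C(f)$ and $A=A(f,\Lambda)\ge1$ with the following properties.*

*(a) For $a<x<b$ in $J$,*
$$\omega(x)\le A\Big(\frac{b-x}{b-a}\,\omega(a)+\frac{x-a}{b-a}\,\omega(b)\Big).$$

*(b) For $x<b$ in $J$,*
$$\frac{D^2\Phi(x)}{D\Phi(x)}\ge-\frac{2D\Phi(x)}{\Phi(b)-\Phi(x)}-C\sum_{k<n}Df_t^k(x).$$

*(c) For $a\le x<b$ in $\Phi(J)$,*
$$DG(a)\ge A^{-1}\Big(\frac{b-x}{b-a}\Big)^2DG(x).$$

*Proof.* Each branch of $f$ is a finite composition of $C^2$ diffeomorphisms of compact intervals and of the maps $x^\ell$ and $1-(1-x)^\ell$ on $[0,1]$. All these factors are Lipschitz, and the power maps have negative Schwarzian derivative.

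Write $\langle a,b\rangle$ for the difference quotient of a map $\phi$. The quantities
$$\frac{\langle a,b\rangle^2}{D\phi(a)D\phi(b)},\qquad \frac{D\phi(x)\langle a,b\rangle}{\langle a,x\rangle\langle x,b\rangle}$$
are multiplicative under composition. They are at least 1 for maps with negative Schwarzian, and at least $e^{-C(b-a)}$ for the diffeomorphic factors. So for $\Phi$ they are at least $e^{-C\Lambda}$. With $\mu=(x-a)/(b-a)$, this gives
$$\omega(x)^2\le e^{C\Lambda}\Big(\frac{\mu}{\langle x,b\rangle}+\frac{1-\mu}{\langle a,x\rangle}\Big)\le A\,\omega(x)\big(\mu\,\omega(b)+(1-\mu)\,\omega(a)\big),$$
which is (a).

Next set
$$\Theta_\phi(x,b)=\frac{D^2\phi(x)}{D\phi(x)}+\frac{2D\phi(x)}{\phi(b)-\phi(x)}-\frac2{b-x}.$$
Then $\Theta_{\psi\circ\phi}(x,b)=D\phi(x)\,\Theta_\psi(\phi x,\phi b)+\Theta_\phi(x,b)$. For the diffeomorphic factors, $\Theta$ is bounded. For negative Schwarzian we have $\Theta\ge0$, because $(\phi(b)-\phi(x))D\phi(x)^{-1/2}$ is convex in $x$ and vanishes at $b$. This proves (b). Integrating (b) gives (c). ∎

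Let $Z\subset\Phi(J)$ be an arc at distance at least $\kappa|\Phi(J)|$ from both ends. By (c) and its mirror image, all $g_t^k$ with $k\le n$ have distortion on $Z$ bounded in terms of $A$ and $\kappa$. Hence so do all $f_t^k$ on $G(Z)$. We call this the **Koebe principle**.

## 3. Changing the parameter

Fix a strip $(J,n)$ at $t$, of total length at most $\Lambda$. Define
$$H(u,x)=\frac1{Df_t^k(x)}\qquad(k\le u<k+1,\ 0\le k\le n),$$
so that $\int H(u,x)\,du=S_n(x)$. While a solution of $\dot\xi=\delta H(u,\xi)$ stays in $J$, it satisfies
$$f_t^k(\xi(u))=f_{t+\delta}^k(\xi(0))+(u-k)\delta\qquad(k\le u\le k+1). \tag{3.1}$$
So this equation describes the orbits of $f_{t+\delta}$ in the coordinates of the strip.

Lemma 2(a) gives the following growth rule. If $x$ lies between $y$ and $z$, and $H(u,x)\ge4A^2H(u,y)$, then
$$H(u,z)\ge\frac{H(u,x)}{4A^2}\Big(\frac{z-y}{x-y}\Big)^2. \tag{3.2}$$

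For a compact arc $F\subset J$, let $w^+(F,n)$ be the least $\delta>0$ for which the solution starting at the left end of $F$ reaches the right end by time $n+1$. Define $w^-(F,n)$ in the same way with $-\delta$, going from right to left. We call these the **weights** of $F$.

Weights increase with $F$ and depend continuously on its endpoints. They satisfy $w^\pm(F,n)\le w^\pm(f_t^kF,m)$ whenever $k+m\le n$. In particular they are at most the length of any floor. In the situation of (2.2), with the connection at $t_1>t$, formula (3.1) and monotonicity give
$$w^+([v,y_n(t)],n)=t_1-t. \tag{3.3}$$

In the next two lemmas $w$ is either $w^+(\cdot,n)$ or $w^-(\cdot,n)$, and $S=S_n$.

**Lemma 3.** *(a) If $F=[a,b]$, then $|F|\le A^2w(F)\,(S(a)+S(b))$.*

*(b) If $F',F''$ are adjacent arcs with common endpoint $x$, then*
$$S(x)\min\{w(F'),w(F'')\}\le8A^2\min\{|F'|,|F''|\}.$$

*Proof.* Part (a) follows from $H(u,x)\le A^2(H(u,a)+H(u,b))$ on $F$.

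For (b), by symmetry let $x=0$ and let $F''=[0,h]$ be the shorter arc. Put $\delta=8A^2h/S(0)$. Call $u$ a *dip* if $H(u,0)\ge4A^2\min_{F''}H(u,\cdot)$.

If the non-dips carry at least half of $\int H(u,0)\,du$, then $\delta\int\min_{F''}H\,du\ge h$. So $w(F'')\le\delta$.

Otherwise the dips carry at least half. At a dip, (3.2) gives
$$H(u,z)\ge\frac{H(u,0)(h-z)^2}{4A^2h^2}\qquad(z\le0). \tag{3.4}$$
Along a solution with parameter $\pm\delta$ that stayed in $F'$, the function $1/(h-\xi)$ would change by at least $\delta S(0)/(8A^2h^2)=1/h$. This is impossible, since its values lie in $(0,1/h]$. So $w(F')\le\delta$. ∎

**Lemma 4.** *There are constants $\Gamma_0>1$ and $P_0$, depending only on $f$ and $\Lambda$, such that the following hold for every $\delta>0$.*

*(a) Let $F_0,F_1,F_2,F_3$ be consecutive arcs in $J$, in either direction, with $|F_2|\le|F_1|/\Gamma_0$ and $|F_3|\le|F_2|/\Gamma_0$. Their weights cannot all lie in $[\delta,8\delta]$.*

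*(b) A compact arc in $J$ that contains $P_0$ disjoint arcs of weight at least $\delta$ has weight greater than $8\delta$.*

*Proof.* (a) Suppose they do. Let $z_j$ be the common endpoint of $F_{j-1}$ and $F_j$. Lemma 3(b) gives $\delta S(z_j)\le C|F_j|$. Lemma 2(a) gives
$$S(z_2)\le2A^2\big((|F_2|/|F_1|)^2S(z_1)+S(z_3)\big).$$
Then Lemma 3(a) gives $|F_2|\le C(|F_2|^2/|F_1|+|F_3|)\le2C|F_2|/\Gamma_0$. This is false for large $\Gamma_0$.

(b) Suppose the weight is at most $8\delta$. Choose points $z_0<\dots<z_{P_0}$ in the arc such that each $[z_j,z_{j+1}]$ has weight at least $\delta$. For $0<j<P_0$, let $m_j$ be the smaller of the two lengths adjacent to $z_j$, and let $i$ minimize $m_i$. Lemma 3 gives $|z_j-z_i|\le Cm_j$.

So the distance from $z_i$ grows by a factor of at least $1+1/C$ at each step away from $i$. If $P_0$ is large, the arcs on one side of $z_i$ can be grouped into four consecutive blocks as in (a), a contradiction. ∎

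**Lemma 5.** *Let $(J,q)$ be a strip at $t$ of total length at most $\Lambda$. Let $Z\subset f_t^qJ$ be a compact arc at distance at least $\kappa|f_t^qJ|$ from both ends. Suppose that $x$ has the word of $J$ at both $t$ and $\tau$, and that $f_t^q(x)$ and $f_\tau^q(x)$ lie in $Z$. Then $Df_\tau^q(x)/Df_t^q(x)$ is bounded above and below in terms of $f,\Lambda,\kappa$.*

*Proof.* Put $\delta=\tau-t$ and let $\xi$ be the solution starting at $x$. By monotonicity, $P(u,x)=f_t^q(\xi(u))$ stays in $Z$ for $0\le u\le q$. It moves monotonically from $f_t^q(x)$ to $f_\tau^q(x)$. For $k<u<k+1$, (3.1) gives
$$\partial_u\log\partial_xP=\delta\,\frac{D^2f_t^{q-k}}{Df_t^{q-k}}\big(f_t^k\xi(u)\big).$$
By Lemma 2(b) and its mirror image, the absolute value of this is at most
$$\frac{2|\partial_uP|}{\kappa|f_t^qJ|}+C\sum_{l<q}\big|\partial_uf_t^l(\xi(u))\big|.$$
The integral over $[0,q]$ is at most $2/\kappa+C\Lambda$. ∎

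**Lemma 6.** *Suppose $y_n=y_n^c$ is defined on $[t-s,t+s]$ and its word is $K$-free. Put $S=|y_n'(t)|$. There is $a=a(f,K)>0$ such that:*

*(i) $aS\le|y_n'(\tau)|\le S/a$ for $|\tau-t|\le as$;*

*(ii) for $j\le n$, the map $g_t^{n-j}$ is defined on the ball of radius $as|y_j'(t)|$ about $y_j(t)$;*

*(iii) for any $m$, if $|y_m(t)-y_n(t)|\le asS$, then $|y_m'(t)|\ge aS$.*

*Proof.* Let $U=[t-s,t+s]$. We have $g_t(y_j(U))\subset y_{j+1}(U)$ for $j<n$. So $g_t^{n-j}$ is defined on $y_j(U)$.

Put the origin at $y_n(t)$. For $k\le u<k+1$, consider $H(u,\cdot)$ on the whole cell of length $k$ containing $0$; for $k=0$ it is the constant 1. By Lemma 1, (3.2) holds there with $A=A(f,K)$. Now reverse the time $u$. For $|\delta|\le s$, the solution $\xi_\delta$ of $\dot\xi=\delta H$ starting at $0$ stays in these cells, by the previous paragraph. It ends at $h(\delta)=y_n(t-\delta)$. We claim that
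$$|h(\delta)|\ge\frac{|\delta|S}{8A^2}\quad(|\delta|\le s),\qquad |h(\delta)|\le16A^2|\delta|S\quad\Big(|\delta|<\frac{s}{32A^2}\Big). \tag{3.5}$$
By symmetry take $\delta>0$, and write $h=h(\delta)$.

*Lower bound.* Consider the times at which $H(u,0)<4A^2H(u,\xi_\delta(u))$. If they carry at least half of $S=\int H(u,0)\,du$, the bound is immediate. Otherwise (3.4) holds on a set of times carrying at least half of $S$. Integrating $1/(h-\xi_{-\delta})$ then gives $1/h\ge\delta S/(8A^2h^2)$, which is the same bound.

*Upper bound.* Suppose $h>16A^2\delta S$. Consider the times at which $\xi_\delta\in[h/2,h]$. Those with $H(u,\xi_\delta)<4A^2H(u,0)$ contribute less than $h/4$ to the displacement. So the others contribute at least $h/4$. At those times, (3.2) gives
$$H(u,\xi_s)\ge \frac{H(u,\xi_\delta)\,\xi_s^2}{4A^2h^2}.$$
Since $\xi_s\ge\xi_\delta\ge h/2$ there, integrating $-1/\xi_s$ gives
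$$\frac2h\ge\frac s\delta\cdot\frac h4\cdot\frac1{4A^2h^2}.$$
Thus $\delta\ge s/(32A^2)$, and (3.5) follows.

Part (i) follows by applying (3.5) at both $t$ and $\tau$. Part (ii) follows from the lower bound applied to $y_j$.

For (iii), let $k$ be least with $S_k(0)\ge S/2$. Then $|y_{n-k}'(t)|\ge Df_t^k(0)\,S/2$. By (ii) and the Koebe principle, all $f_t^i$ with $i\le k$ are defined, with bounded distortion, on a ball about $0$ of radius comparable to $sS$. On that ball $S_k$ is comparable to $S$. If $y_m(t)$ lies in the ball, then $m\ge k$, because $f_t^{m+1}$ is undefined at $y_m(t)$. Hence $|y_m'(t)|\ge S_k(y_m(t))$. ∎

## 4. The power law at the end of a cell

This section contains the only use of the strict inequality $\ell>1$. Fix $t$ and write $g=g_t$.

Suppose $g^m(z)$ is defined. For $1\le i\le m$, let $e_i$ be the left end of the image cell of length $i$ containing $z$. Thus $e_1\le\dots\le e_m<z$. Call the distinct values **records**.

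A record has *age* $i$ if it first appears as $e_{i+1}$. In that case $g^i$ sends it to a point $v\in\mathcal V$, its *type*. This $v$ is the left end of the arc of $f(\Omega)$ containing $g^i(z)$.

**Lemma 7.** *Assume that $f_t$ has no periodic point, or that the forward orbit of $z$ is finite. If $g^k(z)\in(b,z)$ for at most $N$ indices $k\in[1,m]$, then $[b,z)$ contains at most $(N+1)|\mathcal V|$ records.*

*Proof.* Let $e<e'$ be records of the same type $v$, with ages $i<j$. Then $f_t^{j-i}$ maps $[v,g^jz]$ into $[v,g^iz]$. If $g^jz\ge g^iz$, it maps $[v,g^jz]$ into itself, which contradicts either assumption. So $g^jz\in(v,g^iz)$, and therefore $g^{j-i}z\in(e,z)$. Apply this with $e$ the leftmost record of type $v$ in $[b,z)$. ∎

**Lemma 8.** *Given $\Lambda,P,\Gamma$, there is $\theta>0$ with the following property. Suppose that*

* *$g^m$ is defined on $[z,z+\rho]$;*
* *$\sum_{k\le i}|g^kZ|\le\Lambda$ whenever $i\le m$ and $g^i$ is defined on an arc $Z$ with $z\in Z\subset[z-\rho,z+\rho]$;*
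* *there are at most $P$ records in $[z-\rho,z)$, and $z-e_m\le\theta\rho$.*

*Then $Dg^m(z)\ge\Gamma\,Dg^m(z+\rho/2)$.*

*Proof.* Implied constants depend only on $f$ and $\Lambda$. Take a small $\mu>0$ and put $\theta=\mu^{P+1}$. For some $\rho_1\in\{\rho,\mu\rho,\dots,\mu^P\rho\}$ there is no record in $[z-\rho_1,z-\mu\rho_1)$.

Let $i$ be the age of the leftmost record in $[z-\rho_1,z)$, and let $v$ be its type. This record is within $\mu\rho_1$ of $z$, and $g^i$ is defined on $[z-\rho_1,z+\rho_1]$.

Put $z'=z+\rho_1/2$, $z''=z+3\rho_1/4$ and $d=g^iz'-v$. By the Koebe principle,
$$g^iz-v\lesssim\mu d,\qquad g^iz''-g^iz'\asymp d.$$
On the arc $(v,v')$ of $f(\Omega)$ we have
$$Dg(y)\asymp(y-v)^{1/\ell-1}(v'-y)^{1/\ell'-1},$$
where $\ell,\ell'$ are the exponents at its ends. For $y\le g^iz'$ we have $v'-y\gtrsim y-v$, so the second factor is comparable to 1. Hence
$$Dg^{i+1}(z)\gtrsim\mu^{1/\ell-1}Dg^{i+1}(z'),\qquad |g^{i+1}[z',z'']|\gtrsim|g^{i+1}[z,z']|.$$
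Lemma 2(c), applied to $g^{m-i-1}$, now gives $Dg^m(z)\gtrsim\mu^{1/\ell-1}Dg^m(z')$. Applied to $g^m$, it gives $Dg^m(z')\gtrsim Dg^m(z+\rho/2)$. Choose $\mu$ small enough. ∎

## 5. Parameters with unbounded powers

Let $E_K$ be the set of $t\in E$ at which all words are $K$-free. A word is *primitive* if it is not a proper power.

**Proposition 9.** *There are constants $K_0,C$, depending only on $f$, with the following property. Suppose that $t\in E$ and that $\mathbf u^{K_0}$ occurs at $t$, where $\mathbf u$ is primitive of length $q$. Then there is $\delta$, with $0<|\delta|\le C/q$, such that $f_\tau$ has a periodic point for every $\tau$ between $t+\delta$ and $t+2\delta$.*

*Proof.* The $q$ cyclic rotations of $\mathbf u$ are distinct, so their image cells are disjoint. Replace $\mathbf u$ by the rotation whose image cell $I'$ is shortest. Let $I$ be its cell, and let $G=g_t^q:I'\to I$. There is no fixed point, so by symmetry assume $G(z)<z$. There are points $z_1<\dots<z_{K_0-1}$ in $I'$ with $G(z_{j+1})=z_j$.

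*Step 1: Lemma 8 applies at both ends of $I'$.* Let $N$ be the closed arc concentric with $I'$ and twice as long. It meets at most two of the other $q-1$ image cells. For $|k|\le q$, the point $f_t^k(z_2)$ lies in the image cell of the $k$-th rotation. So it lies in $N$ for at most three residues $k$ modulo $q$. By Lemma 7, $N$ contains at most $4|\mathcal V|$ records on each side, for $m=q$. These records are the same for all points of $I'$.

Now let $I'\subset Z\subset N$, with $g_t^i$ defined on $Z$ and $i\le q$. Mark the points $g_t^k(z_2)$ for $0\le k<q$. Each arc $g_t^kZ$ with $k\le\min(i,q-1)$ contains its own marked point, and at most three marked points in all. So these arcs have multiplicity at most 6, and $\sum_{k\le i}|g_t^kZ|\le7|\Sigma|$.

Rescale so that $I'=(0,1)$. By Lemma 8, for every $\Gamma$ there is $\theta=\theta(f,\Gamma)$ such that
$$DG(z)\ge\Gamma\,DG(z')\qquad\text{if }0<z\le\theta z'\text{ and }z'\le\tfrac14. \tag{5.1}$$
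The mirror statement holds at the endpoint 1.

*Step 2: closing parameters.* For $x\in I\cap I'$ put $\delta(x)=w^-([Gx,x],q-1)$. By (3.1), $x$ is periodic for $f_{t-\delta(x)}$. The function $\delta(x)$ is continuous, and it is at most $7|\Sigma|/q$. So it suffices to find two of its values with ratio at least 2.

Let $T=\{z\in I':\Gamma_0^{-1}\le DG(z)\le\Gamma_0\}$. Take the convex hulls of the intersections of $T$ with $(0,\frac14]$, $[\frac14,\frac34]$ and $[\frac34,1)$. By (5.1), each hull has length at most a constant times its distance from $\partial I'$. There are at most four complementary arcs. On each of them, either $DG>\Gamma_0$ throughout or $DG<\Gamma_0^{-1}$ throughout.

If a complementary arc contains six of the points $z_j$, then Lemma 4(a) applies to four consecutive arcs $[z_j,z_{j+1}]$, and we are done.

Otherwise one hull, at distance $d$ from $\partial I'$, contains at least $(K_0-21)/3$ of the $z_j$. So it contains a point $z'$ with $z'-Gz'\lesssim d/K_0$.

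By (5.1) and the Koebe principle, $DG\ge2$ on an arc near the closer endpoint of $I'$. The length of this arc and its distance from that endpoint are both comparable to $d$. The positive function $z-Gz$ has derivative at most $-1$ there, so it takes a value $\gtrsim d$.

Let $T_1$ be the convex hull of this arc and the previous hull. Fix a small constant $\kappa$, independent of $K_0$, with $2\kappa d\le\operatorname{dist}(T_1,\partial I')$. If $K_0$ is large, some $z\in T_1$ satisfies $z-Gz=\kappa d$. The Koebe principle on the $\kappa d$-neighbourhood of $T_1$ gives
$$\frac{\delta(Gz)}{\delta(Gz')}\asymp\frac{z-Gz}{z'-Gz'}\gtrsim K_0.$$
This exceeds 2 when $K_0$ is large. ∎

Let $t\in E$ and fix a word $\mathbf u$ of length $q$. On its cell, $f_t^q$ has no fixed point. It does not fix an endpoint in the limit either, since that would be a connection. So the displacement is bounded away from zero, and only boundedly many powers of $\mathbf u$ occur.

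Hence, if $t\in E\setminus\bigcup_KE_K$, Proposition 9 applies with arbitrarily large $q$. Such a $t$ is not a density point of $E$. Therefore
$$\Big|E\setminus\bigcup_KE_K\Big|=0. \tag{5.2}$$

## 6. Parameters with bounded powers

Fix $K$. A connection at $t$ is **$s$-isolated** if $[t-s,t+s]$ contains no shorter connection.

### 6.1. Existence of isolated connections

**Lemma 10.** *There is $\eta_0=\eta_0(f,K)>0$ such that every interval $W$ with $|E_K\cap W|>0.9|W|$ contains an $\eta_0|W|$-isolated connection.*

*Proof.* We first show that every nondegenerate compact interval $U$ containing some $t\in E_K$ contains a connection.

Some $v\in\mathcal V$ has an infinite $f_t$-orbit. Otherwise the endpoints of all image cells lie in a finite set. In a long orbit segment, two of the last few points then lie in the same complementary component of this set. They have the same backward word, so the word of the segment contains arbitrarily high powers. This contradicts $t\in E_K$.

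If $U$ had no connection, the arcs $T_k=\{f_\tau^k(v)+\tau:\tau\in U\}$ would all lie in $\Omega$. They have length at least $|U|$, so two of them meet. Since $T_{k+1}=f(T_k)+U$, all their successors meet too. The word of $v$ would then be eventually periodic, again a contradiction.

Now start with $(\alpha,\beta)=\operatorname{int}W$. Choose a shortest connection in $(\alpha,\beta)$. If it is farther than $\eta_0|W|$ from both ends, we are done. Otherwise replace the nearer end by it. Repeat while $\beta-\alpha>|W|/2$.

The process is finite. Otherwise the intervals would have a common subinterval of length $|W|/2$. That subinterval contains a connection, which bounds the lengths of all the chosen ones.

Suppose the process ends without success. One end, say $\beta$, has moved by at least $|W|/4$, and hence at least $1/(4\eta_0)$ times. In the final interval choose $t\in E_K\cap(\alpha,\beta-|W|/8)$.

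We obtain $N\ge1/(4\eta_0|\mathcal V||\mathcal C|)$ connections with the same ends $v,c$, with parameters $t_1>\dots>t_N$ and lengths $n_1<\dots<n_N$. No connection shorter than $n_i$ lies in $[t,t_i]$. Put $J_i=[v,y_{n_i}(t)]$. By (2.2) and (3.3), the $J_i$ decrease, and
$$|W|/8\le w^+(J_i,n_i)\le|W|.$$

For $i>1$, the arc $f_t^{n_i-n_1}J_i$ has right end $y_{n_1}(t)$ and omits $v$. So it lies in $J_1$. Thus $J_1$ contains the $N$ floors $f_t^{n_i-n_1}J_N$, and each satisfies
$$w^+(f_t^{n_i-n_1}J_N,n_1)\ge w^+(J_N,n_N)\ge|W|/8.$$
By Lemma 1, at least $N/K$ of them are pairwise disjoint. For small $\eta_0$ this contradicts Lemma 4(b). ∎

**Lemma 11.** *If $|E_K|>0$, then there are $v\in\mathcal V$, $c\in\mathcal C$ and $\eta\in(0,\frac1{10})$ with the following property.*

**(U)** *For every $\varepsilon>0$ there is an interval $W$ such that each subinterval $U$ with $|U|\ge\varepsilon|W|$ meets $E_K$ and contains an $\eta|U|$-isolated connection from $v$ to $c$.*

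*Proof.* Consider sequences of intervals with $|E_K\cap W_j|/|W_j|\to1$. They exist by the density theorem. Call $(v,c)$ *negligible* for such a sequence if, for each $\eta>0$ and all large $j$, the interval $W_j$ contains no $\eta|W_j|$-isolated connection from $v$ to $c$.

Choose a sequence with as many negligible pairs as possible. By Lemma 10, some pair $(v,c)$ is not negligible.

Suppose (U) fails for this pair with $\eta=1/m$, for every large $m$. Then there is $\varepsilon_m>0$ such that, for all large $j$, some interval $U\subset W_j$ with $|U|\ge\varepsilon_m|W_j|$ contains no $|U|/m$-isolated connection from $v$ to $c$. Choose such an interval $U_m$, with $j=j(m)$ sufficiently large. Then $|E_K\cap U_m|/|U_m|\to1$, and the old negligible pairs remain negligible for $(U_m)$. The pair $(v,c)$ is now negligible too, contradicting maximality. ∎

### 6.2. The contradiction

**Proposition 12.** *Property (U) is impossible.*

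*Proof.* Put $p=K(|\mathcal C|+3)+5$. We choose numbers
$$\tfrac12=\sigma_0\gg\sigma_1\gg\dots\gg\sigma_{p-1}\gg\varepsilon,$$
each sufficiently small in terms of $f,K,\eta$ and its predecessors. Take $W$ from (U), and put $s_j=\sigma_j|W|$.

Implied constants depend only on $f,K,\eta$. A subscript $j$, as in $\asymp_j$, also allows dependence on $\sigma_1,\dots,\sigma_{j-1}$, **but not on $\sigma_j$**.

By (U), choose connections $\gamma_1,\dots,\gamma_p$ from $v$ to $c$ such that $\gamma_j$ is $\eta s_{j-1}$-isolated. Take the parameter $t_1$ in the middle half of $W$, and take
$$t_2\in[t_1-2s_1,\,t_1-s_1],\qquad t_{j+1}\in[t_j+s_j,\,t_j+2s_j]\quad(2\le j<p).$$
By isolation, their lengths satisfy $n_1<\dots<n_p$. Each isolation interval meets $E_K$, so all their words are $K$-free. The same holds for the auxiliary connection in Step 2. Every strip below has as its word a factor of one of these words, so Lemma 1 bounds its total length.

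Write
$$Y_j=y_{n_j}^c,\qquad q_j=n_j-n_1,\qquad S=|Y_1'(t_1)|,\qquad L=S|W|.$$
Thus $Y_j(t_j)=v$ and $f_\tau^{q_j}(Y_j(\tau))=Y_1(\tau)$.

**Step 1: all speeds are comparable.** At the parameter $t_{j+1}$, Lemma 6(i) gives
$$|Y_j-Y_{j+1}|=|Y_j-v|\asymp s_j|Y_j'|.$$
Lemma 6(iii), applied to $Y_j$, gives $|Y_{j+1}'|\gtrsim|Y_j'|$. Conversely, either $|Y_j-v|>a\eta s_j|Y_{j+1}'|$, or Lemma 6(iii) applies to $Y_{j+1}$. In both cases $|Y_{j+1}'|\lesssim|Y_j'|$. Hence
$$|Y_j'(\tau)|\asymp S\qquad\text{for }|\tau-t_j|\le a\eta s_{j-1}. \tag{6.1}$$

Lemma 6(iii) also gives a constant $\kappa_0>0$ such that, for $|\tau-t_1|\le3s_1$ and any $m$,
$$|y_m(\tau)-Y_1(\tau)|\le\kappa_0L\quad\Longrightarrow\quad|y_m'(\tau)|\gtrsim S. \tag{6.2}$$
Since $\sigma_1$ is small, this ball contains $v$.

**Step 2: control near each connection.** Let $2\le j<p$. We claim that
$$Df_\tau^{q_j}\asymp_j1\quad\text{on }[Y_j(\tau),v],\qquad\text{for }t_j\le\tau\le t_j+3s_j. \tag{6.3}$$

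Write $q=q_j$. Put $s^*=\kappa s_{j-1}$, with $\kappa$ a small constant. By (U), there is an $\eta s^*$-isolated connection from $v$ to $c$ at some $\tau^*\in[t_j-2s^*,t_j-s^*]$. Its length $n^*$ exceeds $n_j$.

Work first at $\tau^*$. There $v<Y_j$ and $v<Y_1$. The arc $f_{\tau^*}^q[v,Y_j]=[X,Y_1]$ omits $v$, so $v<X<Y_1$. Moreover $X=y_{n^*-q}(\tau^*)$, and by (6.2) its speed is $\gtrsim S$.

Apply Lemma 6(ii) to the auxiliary connection at $X$, and to $\gamma_j$ at $Y_1$. It shows that $g_{\tau^*}^q$ is defined on $[X-2\rho,Y_1+2\rho]$ for some $\rho\asymp_jL$. Put
$$Z=[X-\rho,Y_1+\rho],\qquad J=g_{\tau^*}^qZ.$$

By the Koebe principle, $f_{\tau^*}^q$ has bounded distortion on $J$. Its derivative is $\lesssim_j1$, because $Y_j-v\gtrsim_jL$ and $Y_1-X\lesssim L$. Its derivative is $\gtrsim_j1$, by (6.1) and the inequality $|Y_j'|\ge|Y_1'|/Df_{\tau^*}^q(Y_j)$. In particular $J$ contains a ball about $v$ of radius $\gtrsim_jL$.

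Now let $\tau$ be as in (6.3). The arc $[Y_j(\tau),v]$ has length $\lesssim\sigma_jL$, so it lies in $J$. By (2.2), it has the same word at $\tau$ as at $\tau^*$. Its left end is mapped by $f_\tau^q$ to $Y_1(\tau)$, and
$$f_{\tau^*}^q(Y_j(\tau))\le Y_1(\tau)\le Y_1(\tau^*).$$
So this image lies in $Z$, at distance at least $\rho$ from the right end.

By Lemma 5, $Df_\tau^q\asymp_j1$ on the initial part of the arc that is mapped into $Z$. The image of that part has length $\lesssim_j\sigma_jL$, which is less than $\rho$. So that part is the whole arc, and (6.3) follows.

**Step 3: two scales in one branch.** From now on fix $t=t_p$, and put $X_j=f_t^{q_j}(v)$. By (6.1) and (6.3),
$$X_j-Y_1\asymp_j\sigma_jL\qquad(2\le j<p). \tag{6.4}$$
Hence
$$v<Y_1=X_p<X_{p-1}<\dots<X_2,$$
and the arc $B=(v,X_2)$ lies in the ball of (6.2).

By (2.2) for $\gamma_1$ and $\gamma_2$, the map $f_t^{n_1}$ is defined on $B$. By Lemma 1, successive visits of an orbit to $B$ are more than $n_1/K$ steps apart. So a $K$-th return to $B$ takes more than $n_1$ steps.

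Let $Q$ be the set of points of $B$ whose orbit hits $(\mathcal C-t)\cup\partial B$ before making a $K$-th return to $B$. By injectivity, $|Q|\le K(|\mathcal C|+2)$.

For $3\le j\le p-K$, the orbit of $X_j$ visits $X_{j+1},\dots,X_p\in B$. So it makes a $K$-th return, and $X_j\notin Q$. By the choice of $p$, some arc $[X_j,X_{j-1}]$ with $4\le j\le p-K$ misses $Q$.

On this arc the $K$-th return is a single branch $R=f_t^m$, with $n_1<m\le q_p-q_j$. Put $z=R(X_j)$ and $z'=R(X_{j-1})$. Both points lie in $B$.

**Step 4: the power law is violated.** Let $k=q_j+m$. Then $z=f_t^k(v)=y_{n_p-k}(t)$. By (6.1) and (6.2),
$$S\gtrsim|Y_p'(t)|\ge\frac{|y_{n_p-k}'(t)|}{Df_t^k(v)}\gtrsim\frac{S}{Df_t^k(v)}.$$
With (6.3), this gives $DR(X_j)\gtrsim_j1$. In the same way $DR(X_{j-1})\gtrsim_j1$. By Lemma 2(a), $DR\gtrsim_j1$ on all of $[X_j,X_{j-1}]$.

Let $G=R^{-1}$, and now put $\rho=z'-z$. Since $X_{j-1}-X_j\gtrsim_jL$ and $|B|\lesssim L$, we have $\rho\asymp_jL$. On $[z,z']$ we have $DG\lesssim_j1$, and the average of $DG$ is $\gtrsim_j1$. So $DG\gtrsim_j1$ at some point at distance $\gtrsim_j\rho$ from both ends. By the Koebe principle,
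$$DG(z)\lesssim_j1\lesssim_jDG(z+\rho/2). \tag{6.5}$$

Let $b$ be the left end of the cell of $R$, and let $e$ be the left end of its image cell. Since $m>n_1$, the map $R$ is undefined at $Y_1$. So $Y_1\le b<X_j$. Also $e\ge v$, so $z'-e\lesssim L$. Lemma 2(c) and (6.5) give $DG\gtrsim_j1$ on $(e,z]$. By (6.4),
$$z-e\lesssim_jX_j-b\lesssim_j\sigma_j\rho.$$

All records of $z$ for $g_t^m$ lie in $[v,z)$. Exactly $K$ of the points $g_t^i(z)$, $1\le i\le m$, lie in $B$. The forward orbit of $z$ is finite, because $\gamma_p$ is a connection. By Lemma 7 there are at most $(K+1)|\mathcal V|$ records.

Lemma 8 therefore makes $DG(z)/DG(z+\rho/2)$ as large as we wish, once $\sigma_j$ is small enough in terms of $\sigma_1,\dots,\sigma_{j-1}$. We impose this smallness for every $j$ at the outset. This contradicts (6.5). ∎

Lemma 11 and Proposition 12 give $|E_K|=0$ for every $K$. With (5.2), this proves (2.1).

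## 7. Proof of Theorem B

Connections occur at countably many parameters. Since $\partial_tf_t^q>0$, the equation $f_t^q(x)=x$ locally defines $t$ as a $C^1$ function of $x$. Nonhyperbolic periodic points are critical points of this function. By Sard's theorem, for almost every $t$ there is no connection and all periodic orbits are hyperbolic. Fix such a $t$.

*There are finitely many periodic orbits.* Consider the word of a periodic point over one period. Let $b$ and $e$ be the left ends of its cell and image cell. As there is no connection, $b\ne e$, and similarly at the right ends. So the fixed points in this cell do not accumulate at its ends, and they are finite in number.

If $e>b$, the forward orbit of $e$ repeats the word forever, and $e$ lies on the orbit of a point of $\mathcal V$. If $b>e$, the same holds for the backward orbit of $b$, which lies on the backward orbit of a point of $\mathcal C-t$. So only finitely many periodic itineraries occur.

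*Removing the periodic orbits.* Choose one point $x$ on each periodic orbit. Around $x+t$ choose small arcs $O\Subset O'\Subset\Omega$ with rational endpoints. If the orbit is attracting, require that $O'-t$ lie in its immediate basin and that its first return lie in $O-t$. If it is repelling, require the same for the inverse map. Take the arcs so small that their iterates along one period are disjoint for different orbits.

Define a dissipative exchange $\hat f$ as follows. It equals $f$ outside the arcs $O'$ and is undefined on each $\overline O$. It maps each component of $O'\setminus\overline O$ onto its $f$-image, with a quadratic end at $\partial O$.

Then $\hat f_t$ has no periodic point. Indeed, an orbit that meets some $O'-t$ terminates in forward or backward time. An orbit that avoids these arcs is an orbit of $f_t$, and is not periodic.

Fix one such $\hat f$ for every admissible finite system of rational arcs. This is a countable collection. By (2.1), after discarding a null set of $t$, the map $\hat f_t$ has no arbitrarily long orbit segments.

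So every infinite forward orbit of $f_t$ visits the arcs $O'-t$ infinitely often. If it visits an attracting one, it converges to that periodic orbit. If it visits a repelling one infinitely often, backward contraction shows that its initial point lies on that periodic orbit. Backward orbits are treated in the same way. ∎

## 8. Proof of Theorem A

A field is *Kupka–Smale* if its zeros and closed orbits are hyperbolic and it has no saddle connection. An orbit is *nontrivially recurrent* if it is forward or backward recurrent and is neither a zero nor closed. We use three classical facts about smooth Kupka–Smale fields on $M$ (see [PM, Ch. 4] and [NZ]).

1. Nontrivially recurrent orbits have finitely many distinct closures. Each such orbit meets a closed transversal, which can be taken in any neighbourhood of its closure.
2. Every limit set is a zero, is a closed orbit, or contains a nontrivially recurrent orbit.
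3. If there is no nontrivially recurrent orbit, the field is Morse–Smale.

We also use that Morse–Smale fields form a $C^1$-open set.

Call a field *admissible* if it is $C^\infty$, it is Kupka–Smale, and the eigenvalue ratio at each saddle is irrational. Its saddles are then $C^\infty$ linearizable by Sternberg's theorem [St].

### 8.1. A one-parameter perturbation

Let $X\in\mathcal U$ be admissible and not Morse–Smale. By fact 1, there is a finite disjoint union $\Sigma$ of closed transversals that meets every nontrivially recurrent orbit. To see this, add transversals one at a time, noting that an orbit which avoids a closed transversal has closure disjoint from it.

Take $\Sigma$ with as few components as possible. Orient it using $X$ and the orientation of $M$. Let $f:\Omega\to\Sigma$ be the first return map. It is injective and preserves orientation.

No whole circle lies in $\Omega$. If such a circle were mapped to another component, it could be discarded. If it were mapped to itself, $M$ would be a torus on which $X$ has no zero.

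Let $c\in\partial\Omega$. Its forward orbit does not return to $\Sigma$. It cannot tend to a sink or an attracting closed orbit, since then nearby orbits would not return either. By fact 2, it tends to a saddle. So $c$ is the last intersection of a stable separatrix with $\Sigma$, and $\partial\Omega$ is finite.

Points of $\Omega$ on one side of $c$ pass this saddle and follow an unstable separatrix. That separatrix meets $\Sigma$, by the same argument and the absence of saddle connections. In linearizing coordinates, passage by the saddle is $x\mapsto x^\ell$. Here $\ell=|\lambda_s|/\lambda_u$, where $\lambda_s<0<\lambda_u$ are the eigenvalues.

Hence $f$ is a dissipative exchange if the saddles have negative divergence. If they have positive divergence, then $f^{-1}$ is one.

Choose a flow collar $\Sigma\times[0,\epsilon_0]$, with coordinates $(x,s)$, in which $X=\partial_s$. Let $\beta$ be a smooth function supported in $(0,\epsilon_0)$, with integral 1. Put
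$$X^t=X+t\beta(s)\,\partial_x.$$
The return map of $X^t$ is $f_t$. Its inverse is conjugate to $(f^{-1})_{-t}$. So Theorem B applies for either sign of the divergence.

Orbits of $X^t$ that avoid $\Sigma$ are orbits of $X$. Saddle connections that cross $\Sigma$ occur for only countably many $t$, by strict monotonicity along each word. So for almost every $t$, the field $X^t$ is Kupka–Smale and has no nontrivial recurrence. By fact 3,
$$X^t\text{ is Morse–Smale for almost every }t. \tag{8.1}$$

### 8.2. Generic families

Let $\mathcal B$ be the set of fields in $\mathcal U$ that are not Morse–Smale. It is a countable union of $C^1$-closed sets $\mathcal B_m$. For each $m$, the measure of $\{\lambda:X_\lambda\in\mathcal B_m\}$ is an upper semicontinuous function of the family. By Baire's theorem it suffices to show, for each $\varepsilon>0$, that the families with $|\{\lambda:X_\lambda\in\mathcal B\}|<\varepsilon$ are dense.

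*Making almost every member admissible.* Start with a $C^\infty$ family. Choose finitely many smooth fields $Z_i$ whose 1-jets span at every point. Consider
$$\operatorname{Rot}_\vartheta\Big(X_\lambda+\sum_ia_iZ_i\Big),$$
where $\operatorname{Rot}_\vartheta$ rotates tangent vectors by the angle $\vartheta$.

For fixed $(\lambda,\vartheta)$ and almost every $(a_i)$, the zeros are hyperbolic and the saddle ratios are irrational. This follows from Sard's theorem, since the excluded 1-jets form countably many submanifolds of codimension at least 3.

Rotation splits each saddle connection with nonzero speed. It also changes the return map of each closed orbit with nonzero speed [D]. So, for a field with nondegenerate zeros, almost every $\vartheta$ gives no saddle connection and only hyperbolic closed orbits.

By Fubini's theorem, after an arbitrarily small perturbation, $X_\lambda$ is admissible for almost every $\lambda$.

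*Removing recurrence.* A $C^1$-small perturbation of a closed transversal meets the same orbits. So the data $(\Sigma,\epsilon_0,\beta)$ of §8.1 can be taken from a fixed countable list. The $i$-th datum defines $X_\lambda^t$, smoothly in $(\lambda,t)$, for $\lambda$ in an open set $N_i$.

Let $\Pi_i\subset N_i$ be the measurable set where (8.1) holds for the $i$-th datum. The sets $\Pi_i$ cover almost all of $\{\lambda:X_\lambda\in\mathcal B\}$.

Choose a compact set $Q_0$ of Morse–Smale parameters and finitely many compact sets $Q_i\subset\Pi_i$. Take them pairwise disjoint and covering $\{\lambda:X_\lambda\in\mathcal U\}$ up to measure less than $\varepsilon$. Choose bump functions $\chi_i$ that equal 1 on $Q_i$ and have disjoint supports in $N_i\setminus Q_0$. On the support of $\chi_i$, replace $X_\lambda$ by $X_\lambda^{t\chi_i(\lambda)}$.

This creates no zeros and changes nothing near the existing ones. So membership in $\mathcal U$ is unchanged. By Fubini's theorem, for almost every $t$, the new family is Morse–Smale at almost every point of $Q_0\cup\bigcup_iQ_i$. Taking $t$ small proves density.

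Finally, for a Morse–Smale field, the complement of the basins of the sinks and attracting closed orbits is a finite union of points and smooth curves. This gives the statement about physical measures. ∎
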